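\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Spaces of pure states of separable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
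We determine the space of pure states of a separable simple C*-algebra, with its weak$^*$ topology. Unless the algebra is an algebra of compact operators, this space is homeomorphic to $\ell_2$, and in particular it is contractible. The best previous result was the vanishing of its homotopy groups for algebras of real rank zero. For an arbitrary separable algebra, we show that the pure states and the primitive ideal space have the same fundamental group, and that they have the same weak homotopy type if the algebra is nowhere scattered. As applications, we prove that continuous fields of simple non-elementary algebras admit continuous fields of pure states over finite dimensional bases but not in general, and we extend the Kishimoto--Ozawa--Sakai theorem to continuous families of states.
\end{abstract}

\maketitle

\section{Introduction}

The pure states of a commutative C*-algebra, with the weak$^*$ topology, form a locally compact space from which the algebra can be recovered. For a non-commutative algebra $A$, the space of pure states $P(A)$ is much harder to describe. In 1960, Glimm \cite{gl} showed that it can be dense in the space of all states, and soon afterwards Tomiyama and Takesaki \cite{tt} characterized the algebras for which this happens. These include all simple algebras that are \emph{non-elementary}, that is, not isomorphic to the compact operators on a Hilbert space. In 1967, Powers \cite{po} proved that the automorphisms of a UHF algebra act transitively on its pure states. Kishimoto, Ozawa and Sakai \cite{kos} extended this to every separable simple algebra. Each such algebra therefore determines a homogeneous Polish space $P(A)$, and the problem is to identify it.

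Progress on this problem has been gradual. By work of Eilers \cite{ei}, the space is connected and locally connected, and hence path connected (see also \cite{smq}). The question received new attention from the theory of topological phases of matter, where a parametrized quantum spin system gives a weak$^*$ continuous family of pure states. Beaudry, Hermele, Moreno, Pflaum, Qi and Spiegel \cite{bhm} proved that $P(A)$ is simply connected when $A$ is a UHF algebra. The strongest result we know of is due to Spiegel and Pflaum \cite{sp}: all homotopy groups of $P(A)$ vanish if $A$ is separable, simple, non-elementary and of real rank zero. This leaves two questions open. The first is whether $P(A)$ is contractible. That does not follow from their theorem, even for the CAR algebra, unless one knows that $P(A)$ has the homotopy type of a CW complex. The second is what happens for algebras with few projections, such as the Jiang--Su algebra or the reduced C*-algebra of a free group.

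In this article we answer both questions by finding the homeomorphism type of $P(A)$. We then treat algebras that are not simple.

\subsection{The space of pure states}

Our method comes from ergodic theory. Iommi and Velozo \cite{iv} showed that the ergodic measures of a transitive countable Markov shift form a copy of $\ell_2$. They place the non-compact convex set of invariant measures inside a compact one, in which the periodic measures remain dense. They then adapt an argument of Lindenstrauss, Olsen and Sternfeld \cite{los} to identify the original ergodic measures, without the extreme points added at infinity, with the pseudo-interior of the Hilbert cube.

We apply this idea to the state space $S(A)$ and its weak$^*$ closure $\bar S(A)$. The argument in \cite{iv,los} uses uniqueness of the ergodic decomposition, whereas $\bar S(A)$ is a simplex only when $A$ is commutative. We get around this by using pairwise inequivalent pure states in place of periodic measures.

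We call $A$ \emph{primitive antiliminal} if it has a faithful irreducible representation whose image contains no non-zero compact operator. Every simple non-elementary algebra has this property.

\begin{theorem}\label{thm:main}
Let $A$ be a separable primitive antiliminal C*-algebra. Then there is a homeomorphism from $[-1,1]^\N$ onto $\bar S(A)$ that carries $(-1,1)^\N$ onto $P(A)$. In particular, $P(A)$ is homeomorphic to $\ell_2$, and it is contractible.
\end{theorem}

Thus the pure states of a separable simple algebra form either the projective space of a Hilbert space $H$, when $A\cong\K(H)$, or a copy of $\ell_2$. The theorem also covers the full C*-algebra of the free group $F_2$, which is primitive and has no non-trivial projections \cite{choi}. Hence the extreme normalized positive definite functions on $F_2$ form a copy of $\ell_2$. The same proof applies to states with a symmetry.

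\begin{theorem}\label{thm:chain}
For $q\ge2$, the space of translation invariant pure states of the quantum spin chain $\bigotimes_{\Z}M_q(\CC)$ is homeomorphic to $\ell_2$.
\end{theorem}

\subsection{Algebras with ideals}

Let $\Prim(A)$ be the primitive ideal space of $A$, and let $\kappa:P(A)\to\Prim(A)$ send a pure state to the kernel of its GNS representation. Consider the following condition.
\begin{itemize}
\item[(N)] No irreducible representation of $A$ of dimension at least two has a non-zero compact operator in its image.
\end{itemize}
Commutative algebras satisfy (N). So do the \emph{nowhere scattered} algebras of Thiel and Vilalta \cite{tv1}, which are those satisfying the same condition in all dimensions. These include all purely infinite algebras and all algebras that absorb the Jiang--Su algebra.

\begin{theorem}\label{thm:prim}
Let $A$ be a separable C*-algebra.
\begin{enumerate}
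\item The map $\kappa$ induces a bijection on path components. At every base point it induces an isomorphism on $\pi_1$ and a surjection on $\pi_2$.
\item If $A$ satisfies \emph{(N)}, then $\kappa$ is a weak homotopy equivalence.
\item Conversely, if $\kappa$ is a weak homotopy equivalence for every ideal of every quotient of $A$, then $A$ satisfies \emph{(N)}.
\end{enumerate}
\end{theorem}

\subsection{Families of pure states}

When $\Prim(A)$ is Hausdorff, $A$ is a continuous field of simple algebras over $\Prim(A)$, and a continuous section of $\kappa$ is a continuous field of pure states. For elementary fibres there are classical obstructions to the existence of such a section, such as the Dixmier--Douady class \cite{dd}. For non-elementary fibres, an obstruction can appear only in infinite dimensions.

\begin{theorem}\label{thm:field}
Let $A$ be a separable C*-algebra such that $\Prim(A)$ is Hausdorff and every simple quotient is non-elementary.
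\begin{enumerate}
\item If $\Prim(A)$ has finite covering dimension, then $\kappa$ has a continuous section. Moreover, every continuous section over a closed set extends to a global one.
\item There is a unital algebra of this kind, with every simple quotient isomorphic to the CAR algebra, for which $\kappa$ has no continuous section.
\end{enumerate}
\end{theorem}

The algebra in (b) is also a nowhere scattered algebra without the Global Glimm Property (see Remark \ref{rem:glimm}).

Our last result is a version with parameters of the theorem of Kishimoto, Ozawa and Sakai. Norm continuous families of states were studied in \cite{smq}, by means of a continuous Kadison transitivity theorem. Here we only assume weak$^*$ continuity.

\begin{theorem}\label{thm:kos}
Let $A$ be a separable simple non-elementary C*-algebra, let $X$ be a finite dimensional compact metric space, and let $\phi,\psi:X\to P(A)$ be continuous. Then there are approximately inner automorphisms $\alpha_x$ of $A$ such that $\psi_x=\phi_x\circ\alpha_x$ for every $x\in X$, and $x\mapsto\alpha_x(a)$ is norm continuous for every $a\in A$.
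\end{theorem}

This fails for $A=M_2(\CC)$, since the fibration $SO(3)\to\Sph^2$ has no section.

\section{Preliminaries}

This section fixes the notation and states the results from topology that we use. Throughout, $A$ is a non-zero separable C*-algebra, ideals are closed and two-sided, and $I=[0,1]$. A space is \emph{$n$-connected} if it is non-empty and every map into it from a sphere $\Sph^m$, $0\le m\le n$, extends to the ball.

\subsection{States and representations}

Let $\tilde A$ be $A$ if $A$ is unital, and its unitization otherwise. Let $Q(A)$ be the set of positive functionals of norm at most one, with the weak$^*$ topology. It is compact and convex, and its extreme points are the pure states and $0$ (see \cite[2.5.5]{di}).

Fix a dense sequence $(a_j)_j$ in the set of self-adjoint contractions of $A$. The map $\phi\mapsto(2^{-j}\phi(a_j))_j$ is an affine homeomorphism from $Q(A)$ onto a subset of $\ell_2$. We denote by $\eta$ the metric that it induces on $Q(A)$. Balls for $\eta$ are convex, and a set has the same diameter as its convex hull.

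Given an irreducible representation $\pi$ on $H$ and a unit vector $\xi\in H$, the \emph{vector state} $\omega_\xi=\langle\pi(\cdot)\xi,\xi\rangle$ is pure. The space $H$ is separable, and $\pi(A)$ either contains $\K(H)$ or meets it only in $0$ (see \cite[4.1.10]{di}). Two pure states are \emph{equivalent} if their GNS representations are unitarily equivalent. The space $P(A)$ is Polish, and $\kappa$ is a continuous open surjection (see \cite[4.3.2 and 4.3.3]{pe}).

\subsection{The Hilbert cube}

A subset $B$ of a compact metric space $C$ is a \emph{$T$-set} if, for every $n$, every continuous map $I^n\to C$ is a uniform limit of continuous maps $I^n\to B$. We use the following theorem from \cite{bp}, in the form in which it is applied in \cite[Section 5]{iv}.

\begin{theorem}\label{thm:bp}
Let $C\subseteq\ell_2$ be an infinite dimensional compact convex set. Let $B$ be a set of extreme points of $C$ that is both a $G_\delta$-set and a $T$-set. Then there is a homeomorphism from $[-1,1]^\N$ onto $C$ that carries $(-1,1)^\N$ onto $B$.
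\end{theorem}

By Anderson's theorem \cite{an}, $(-1,1)^\N$ is homeomorphic to $\ell_2$.

\subsection{Continuous selections}

A family $\mathcal S$ of subsets of a space $Y$ is \emph{equi-$LC^n$} if every neighbourhood $U$ of a point of $\bigcup\mathcal S$ contains a neighbourhood $V$ of that point with the following property: for $S\in\mathcal S$ and $m\le n$, every map $\Sph^m\to S\cap V$ is null-homotopic in $S\cap U$. A map $\Phi:X\to\mathcal S$ is \emph{lower semicontinuous} if $\{x:\Phi(x)\cap U\ne\emptyset\}$ is open for every open $U\subseteq Y$. A \emph{selection} is a continuous map $g$ with $g(x)\in\Phi(x)$ for all $x$ in its domain. The next result is due to Michael \cite[Theorem 1.2]{mi}. It is also used, in a different way, in \cite{sp}.

\begin{theorem}\label{thm:michael}
Let $X$ be a metrizable space of covering dimension at most $n+1$, and let $Y$ be completely metrizable. Let $\mathcal S$ be an equi-$LC^n$ family of closed $n$-connected subsets of $Y$, and let $\Phi:X\to\mathcal S$ be lower semicontinuous. Then every selection defined on a closed, possibly empty, subset of $X$ extends to a selection on $X$.
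\end{theorem}

\section{Affine geometry of $\bar S(A)$}

The set $\bar S(A)$ equals $S(A)$ when $A$ is unital, and it equals $Q(A)$ otherwise. In the second case the compactification adds one extreme point, the zero functional, which plays the role of the point mass at infinity in \cite{iv}. In this section we prove the two facts about $\bar S(A)$ on which Theorem \ref{thm:main} rests.

\subsection{Density of inequivalent pure states}

\begin{definition}
A non-empty compact convex set $C\subseteq Q(A)$ has \emph{enough pure states} if, for every finite set $F\subseteq P(A)$, the pure states in $C$ that are equivalent to no member of $F$ are dense in $C$.
\end{definition}

The next two statements are classical in substance (see \cite{gl,di}). We derive them from Glimm's lemma \cite[11.2.1]{di}: if a C*-algebra of operators on $H$ contains the identity, then each of its states that vanishes on its compact operators is a weak$^*$ limit of vector states.

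\begin{lemma}\label{lem:glimm}
Let $\pi$ be a faithful irreducible representation of $A$ on $H$ such that $\pi(A)\cap\K(H)=0$. For every $\phi\in\bar S(A)$ there is a weakly null sequence of unit vectors $(\xi_n)_n$ in $H$ such that $\omega_{\xi_n}\to\phi$.
\end{lemma}

\begin{proof}
The representation $\pi$ extends to a faithful unital representation of $\tilde A$, and $\phi$ extends to a state of $\tilde A$. If $T\in\pi(\tilde A)$ is compact, then $\pi(A)T\subseteq\pi(A)\cap\K(H)=0$, so $T=0$. Hence $\phi$ defines a state of the separable C*-algebra $\pi(\tilde A)+\K(H)$ that vanishes on $\K(H)$. By Glimm's lemma, this state is the limit of a sequence of vector states. Testing on rank one projections shows that the vectors tend weakly to zero.
\end{proof}

\begin{proposition}\label{prop:enough}
If $A$ is primitive antiliminal, then $\bar S(A)$ has enough pure states.
\end{proposition}

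\begin{proof}
Let $\pi$ be as in Lemma \ref{lem:glimm}. Its vector states are pure, and they are dense in $\bar S(A)$. Since $P(A)$ is a Baire space, it is enough to prove that every equivalence class is meagre in $P(A)$.

Let $U$ be a non-empty open subset of $P(A)$, and pick a vector state $\omega_\xi\in U$. There are weakly null unit vectors $\xi_n$ with $\omega_{\xi_n}\to\omega_\xi$, so $\omega_{\xi_n}\in U$ for large $n$. By Kaplansky's density theorem, $\omega_{\xi_n}-\omega_\xi$ has the same norm on $A$ as on the algebra of all bounded operators. Evaluating it at $1-2p$, where $p$ is the projection onto $\CC\xi$, gives
\[
\|\omega_{\xi_n}-\omega_\xi\|\ge2-2|\langle\xi_n,\xi\rangle|^2\longrightarrow2 .
\]
So $U$ is not contained in a closed norm ball of radius $1/2$. Such balls are weak$^*$ closed, and therefore they meet $P(A)$ in nowhere dense sets. An equivalence class consists of the vector states of one representation on a separable Hilbert space, so it is covered by countably many of these balls.
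\end{proof}

\subsection{Faces spanned by pure states}

\begin{lemma}\label{lem:face}
Let $\omega_1,\dots,\omega_m$ be pairwise inequivalent pure states, and let $F$ be their convex hull. Then the $\omega_i$ are linearly independent. Moreover, if $\psi,\psi'\in Q(A)$ and $\frac12(\psi+\psi')\in F$, then $\psi,\psi'\in F$.
\end{lemma}

\begin{proof}
Let $(\pi_i,H_i,\xi_i)$ be the GNS triple of $\omega_i$, and put $\pi=\bigoplus_i\pi_i$. By Schur's lemma, the commutant $\pi(A)'$ is spanned by the projections onto the $H_i$. These projections thus belong to $\pi(A)''$, the weak closure of $\pi(A)$, and this gives the linear independence.

Write $\frac12(\psi+\psi')=\sum_it_i\omega_i=\langle\pi(\cdot)\xi,\xi\rangle$, where $\xi=\bigoplus_i\sqrt{t_i}\,\xi_i$. Since $\psi$ is dominated by twice this functional, there is a positive $T\in\pi(A)'$ with $\psi=\langle\pi(\cdot)T\xi,\xi\rangle$ (see \cite[2.5.1]{di}). Hence $\psi=\sum_is_i\omega_i$ with $s_i\ge0$. The norm is additive on positive functionals, so $\|\psi\|+\|\psi'\|=2$. This forces $\sum_is_i=\|\psi\|=1$. The same argument applies to $\psi'$.
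\end{proof}

\begin{remark}
Inequivalence is essential. Two distinct vector states of one irreducible representation generate a face that contains the vector states of the whole plane spanned by the two vectors. That face can have large diameter, however close the two states are.
\end{remark}

\section{The space of pure states}

We now prove Theorems \ref{thm:main} and \ref{thm:chain}, following the scheme of \cite[Section 5]{iv} and \cite[Section 3]{los}. For $k\in\N$, let $O_k$ be the set of non-zero $\phi\in Q(A)$ that cannot be written as $\frac12(\psi+\psi')$ with $\psi,\psi'\in Q(A)$ and $\eta(\psi,\psi')\ge1/k$.

\begin{lemma}\label{lem:gdelta}
Each $O_k$ is open in $Q(A)$, and $P(A)=\bigcap_kO_k$.
\end{lemma}

\begin{proof}
The complement of $O_k$ is the union of $\{0\}$ with the image of a compact set under the midpoint map. The intersection of the $O_k$ is the set of non-zero extreme points of $Q(A)$.
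\end{proof}

\begin{lemma}\label{lem:tset}
If $C$ has enough pure states, then $C\cap P(A)$ is a $T$-set of $C$.
\end{lemma}

\begin{proof}
Fix $n$. The continuous maps $I^n\to C$ form a complete metric space, and those with image in $O_k$ form an open subset. By Lemma \ref{lem:gdelta} and Baire's theorem, it suffices to prove that this subset is dense for each $k$.

Let $f:I^n\to C$ be continuous and let $0<\eps<1/k$. Triangulate $I^n$ so that the image of each simplex under $f$ has diameter less than $\eps/3$, and let $t_1,\dots,t_r$ be the vertices. Choose pure states $\omega_1,\dots,\omega_r\in C$ one after another, each inequivalent to the preceding ones, with $\eta(\omega_j,f(t_j))<\eps/3$. Let $g:I^n\to C$ be the map that is affine on each simplex and sends $t_j$ to $\omega_j$.

Let $x$ belong to a simplex $\Delta$. The states assigned to the vertices of $\Delta$ lie within $2\eps/3$ of $f(x)$. By convexity, so does $g(x)$. The mutual distances of these states are less than $\eps$, so their convex hull $g(\Delta)$ has diameter less than $1/k$. If $g(x)=\frac12(\psi+\psi')$ with $\psi,\psi'\in Q(A)$, then Lemma \ref{lem:face} gives $\psi,\psi'\in g(\Delta)$, and hence $\eta(\psi,\psi')<1/k$. Finally, $g(x)$ is a state, so it is not zero. Thus $g(I^n)\subseteq O_k$.
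\end{proof}

\begin{proposition}\label{prop:cube}
If $C$ has enough pure states, then there is a homeomorphism from $[-1,1]^\N$ onto $C$ that carries $(-1,1)^\N$ onto $C\cap P(A)$.
\end{proposition}

\begin{proof}
The set $C$ contains infinitely many pairwise inequivalent pure states, so it is infinite dimensional by Lemma \ref{lem:face}. The points of $C\cap P(A)$ are extreme in $C$. Lemmas \ref{lem:gdelta} and \ref{lem:tset} give the remaining hypotheses of Theorem \ref{thm:bp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:enough}, we can apply Proposition \ref{prop:cube} to $C=\bar S(A)$.
\end{proof}

\begin{remark}
The first assertion of Theorem \ref{thm:main} holds for no other separable algebra. Indeed, it implies that $A\ne\CC$ and that $P(A)$ is dense in $S(A)$, and then $A$ is primitive antiliminal by \cite{tt}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
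Let $\theta$ be the shift of $A=\bigotimes_\Z M_q(\CC)$, and let $C$ be the set of $\theta$-invariant states. Fannes, Nachtergaele and Werner \cite{fnw} proved that $C\cap P(A)$ is weak$^*$ dense in $C$.

Suppose that $\phi,\psi\in C\cap P(A)$ are equivalent. By Kadison's transitivity theorem, $\psi=\phi(u^*\cdot u)$ for some unitary $u\in A$. For every $a\in A$ we have $\|[u,\theta^n(a)]\|\to0$, and therefore
\[
\psi(a)-\phi(a)=\phi\big(u^*\theta^n(a)u-\theta^n(a)\big)\longrightarrow0 .
\]
So each equivalence class meets $C$ in at most one point. The convex set $C$ has more than one point, hence no isolated points, and a dense subset of $C$ stays dense when finitely many points are removed. Thus $C$ has enough pure states, and Proposition \ref{prop:cube} applies.
\end{proof}

\section{The primitive ideal space}

In this section we prove Theorem \ref{thm:prim} by applying Theorem \ref{thm:main} to all primitive quotients at once. For $\p\in\Prim(A)$ put
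\[
P_\p=\{\phi\in P(A):\phi(\p)=0\}=\kappa^{-1}\big(\overline{\{\p\}}\big).
\]
This is a closed subset of $P(A)$, canonically homeomorphic to $P(A/\p)$.

\subsection{Slices}

A \emph{slice} is a set of the form $\{\phi\in P(A):\phi(a)>c\}$, where $a\in A$ is self-adjoint and $c\in\R$. The whole of $P(A)$ is a slice. Choquet's lemma \cite[Proposition 25.13]{cho} states that the open half-spaces containing an extreme point of a compact convex set cut out a neighbourhood base at that point. Hence the slices form a base for the topology of $P(A)$.

The following lemma is a special case of an argument of Eilenberg and Wilder \cite{ew}.

\begin{lemma}\label{lem:ew}
Let $D$ be a subset of a metric space $Y$, and let $\mathcal B$ be a base of $Y$ such that $U\cap D$ is $1$-connected for every $U\in\mathcal B$. Then every $U\in\mathcal B$ is $1$-connected.
\end{lemma}

\begin{proof}
It is enough to show that every loop $\gamma:\Sph^1\to U$, constant or not, is freely homotopic in $U$ to a loop in $U\cap D$. By compactness, there are successively finer subdivisions $\mathcal P_0,\mathcal P_1,\dots$ of $\Sph^1$ into finitely many closed arcs, and sets $U_{n,J}\in\mathcal B$ for $J\in\mathcal P_n$, such that
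\[
\gamma(J)\subseteq U_{n,J}\subseteq U,\qquad\operatorname{diam}U_{n,J}<2^{-n},\qquad U_{n+1,J'}\subseteq U_{n,J}\ \text{ if }J'\subseteq J .
\]
For each vertex $s$ of $\mathcal P_n$, choose $V_{n,s}\in\mathcal B$ that contains $\gamma(s)$ and lies in $U_{n,J}$ for both arcs $J$ adjacent to $s$. We can arrange that $V_{n+1,s}\subseteq V_{n,s}$.

Define $h:\Sph^1\times(0,1]\to U\cap D$ as follows. For each vertex $s$ of $\mathcal P_n$, send $(s,2^{-n})$ to a point of $V_{n,s}\cap D$. Next, send each edge $\{s\}\times[2^{-n-1},2^{-n}]$ to a path in $V_{n,s}\cap D$, and each edge $J\times\{2^{-n}\}$ to a path in $U_{n,J}\cap D$. The boundary of the rectangle $J\times[2^{-n-1},2^{-n}]$ is now mapped into $U_{n,J}\cap D$, and we fill it in within that set. If $t\le2^{-n}$, then $h(s,t)$ is within $2^{-n}$ of $\gamma(s)$. So $h$ extends continuously by $h(s,0)=\gamma(s)$.
\end{proof}

\begin{lemma}\label{lem:slice}
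Let $U$ be a slice that meets $P_\p$. Then $U\cap P_\p$ is $1$-connected. If $A$ satisfies \emph{(N)}, then $U\cap P_\p$ is $n$-connected for every $n$.
\end{lemma}

\begin{proof}
The set $U\cap P_\p$ is a slice of $P(A/\p)$. We may therefore assume that $\p=0$, so that $A$ has a faithful irreducible representation $\pi$ on a space $H$. Write $U=\{\phi\in P(A):\phi(a)>c\}$.

Suppose first that $\pi(A)\cap\K(H)=0$. By Theorem \ref{thm:main}, the homotopy $(y,t)\mapsto(1-t)y$ of the Hilbert cube gives a homotopy $h:\bar S(A)\times I\to\bar S(A)$ with $h(\phi,0)=\phi$ and $h(\phi,t)\in P(A)$ for $t>0$. A map $f:\Sph^m\to U$ extends to a map $\bar f$ from the unit ball to the relatively open convex set $\{\phi\in\bar S(A):\phi(a)>c\}$. For small $\eps>0$, the map $z\mapsto h(\bar f(z),\eps(1-|z|))$ extends $f$ and takes values in $U$. So $U$ is $n$-connected for all $n$.

Suppose now that $\K(H)\subseteq\pi(A)$. Under (N) this means that $A=\CC$, and $U$ is a point. In general, let $D$ be the set of vector states of $\pi$. For each $\xi$, the function $\omega_\zeta\mapsto|\langle\zeta,\xi\rangle|^2$ is weak$^*$ continuous on $D$. Hence $D$ is homeomorphic to the projective space $\PP(H)$ with its norm topology.

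Let $H_+$ be the spectral subspace of $\pi(a)-c$ corresponding to $(0,\infty)$. It is non-zero, because $U\ne\emptyset$ and $\pi$ is faithful on $\tilde A$. Write $\xi=\xi_++\xi_-$ with $\xi_+\in H_+$ and $\xi_-\perp H_+$. The set $U\cap D$ consists of the lines $[\xi]$ with $\langle(\pi(a)-c)\xi,\xi\rangle>0$. The maps $[\xi]\mapsto[\xi_++t\xi_-]$, $t\in I$, form a deformation retraction of this set onto $\PP(H_+)$, which is $1$-connected. This holds for every non-empty slice, so Lemma \ref{lem:ew} finishes the proof.
\end{proof}

\subsection{Lifting maps}

\begin{proposition}\label{prop:lift}
Let $X$ be a metrizable space of finite covering dimension. Assume that $\dim X\le2$ or that $A$ satisfies \emph{(N)}. Let $X_0\subseteq X$ be closed, and let $f:X\to\Prim(A)$ and $g_0:X_0\to P(A)$ be continuous maps with $\kappa\circ g_0=f|_{X_0}$. Then $g_0$ has a continuous extension $g:X\to P(A)$ with $g(x)\in P_{f(x)}$ for all $x$. Moreover, $\kappa\circ g$ is homotopic to $f$ relative to $X_0$.
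\end{proposition}

\begin{proof}
Take $n=1$ if $\dim X\le2$, and $n=\dim X$ otherwise. By Lemma \ref{lem:slice}, the sets $P_\p$ are $n$-connected. They form an equi-$LC^n$ family, since we can take $V$ to be a slice in the definition. If $U\subseteq P(A)$ is open, then so is $\kappa(U)$, and therefore
\[
P_\p\cap U\ne\emptyset\iff\overline{\{\p\}}\cap\kappa(U)\ne\emptyset\iff\p\in\kappa(U).
\]
Thus $x\mapsto P_{f(x)}$ is lower semicontinuous, and Theorem \ref{thm:michael} provides $g$.

Put $h(x,t)=f(x)$ for $t<1$ and $h(x,1)=\kappa(g(x))$. Since $\kappa(g(x))$ lies in the closure of $\{f(x)\}$, every open set $W$ that contains $\kappa(g(x))$ also contains $f(x)$. Hence
\[
h^{-1}(W)=\big(f^{-1}(W)\times[0,1)\big)\cup\big((\kappa\circ g)^{-1}(W)\times I\big),
\]
which is open. So $h$ is the required homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prim}]
Proposition \ref{prop:lift}, with $X=\Sph^m$ and $X_0$ a point, shows that $\kappa$ is surjective on $\pi_m$. With $X$ the ball of dimension $m+1$ and $X_0=\Sph^m$, it shows that $\kappa$ is injective on $\pi_m$. For an arbitrary algebra the first argument applies when $m\le2$ and the second when $m\le1$. Under (N) both apply for all $m$. This proves (a) and (b).

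If (N) fails, then some quotient of $A$ has an ideal isomorphic to $\K(H)$ with $\dim H\ge2$. Its primitive ideal space is a point, while its pure state space $\PP(H)$ has $\pi_2\cong\Z$. This proves (c).
\end{proof}

\section{Continuous fields of pure states}

This section contains the proof of Theorem \ref{thm:field}.

\begin{proof}[Proof of Theorem \ref{thm:field} (a)]
The space $X=\Prim(A)$ is locally compact, second countable and Hausdorff, so it is metrizable. Its points are closed, so $P_\p=\kappa^{-1}(\p)$. Apply Proposition \ref{prop:lift} to the identity map of $X$.
\end{proof}

For part (b) we build a field over an infinite product, as in the examples of Dixmier and Douady \cite{dd} and of Hirshberg, R\o rdam and Winter \cite{hrw}. The obstruction is a known Borsuk--Ulam theorem for products of spheres (see \cite{fh,ra}), whose short proof we include.

Let $E=\prod_{i\ge1}\Sph^{2^{i-1}}$. The compact group $G=\prod_{i\ge1}\{\pm1\}$ acts freely on $E$ by multiplication in each coordinate. For a finite set $J$ of positive integers, put $\chi_J(g)=\prod_{i\in J}g_i$. A function $f:E\to\R$ has \emph{parity} $J$ if $f(gz)=\chi_J(g)f(z)$ for all $g\in G$ and $z\in E$.

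\begin{lemma}\label{lem:bu}
For each non-empty finite set $J$, let $f_J:E\to\R$ be a continuous function of parity $J$. Then the functions $f_J$ have a common zero.
\end{lemma}

\begin{proof}
By compactness, it suffices to treat the sets $J\subseteq\{1,\dots,n\}$ for each $n$. Fix the coordinates of index larger than $n$. The functions $f_J$ then define a section of the vector bundle $\bigoplus_J\bigotimes_{i\in J}L_i$ over $\prod_{i\le n}\R\PP^{2^{i-1}}$, where $L_i$ is the tautological line bundle of the $i$th factor. The top Stiefel--Whitney class of this bundle is
\[
\prod_{\emptyset\ne J\subseteq\{1,\dots,n\}}\ \sum_{i\in J}t_i\ \in\ \mathbb F_2[t_1,\dots,t_n]\big/\big(t_i^{2^{i-1}+1}:i\le n\big).
\]
Consider the coefficient of $\prod_it_i^{2^{i-1}}$. The variable $t_n$ appears in exactly $2^{n-1}$ factors, so it must be chosen from each of them. The remaining factors form the same product for $n-1$. By induction the coefficient is $1$. The class is thus non-zero, and every section vanishes somewhere.
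\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field} (b)]
Let $M=\bigotimes_{k\ge1}M_2(\CC)$ be the CAR algebra and let $\tau$ be its tracial state. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Define a continuous action $\alpha$ of $G$ on $M$ by letting the generators of index $2k-1$ and $2k$ act on the $k$th factor by conjugation with $\sigma_1$ and $\sigma_3$, respectively.

For a finite set $J$, let $w_J$ be the elementary tensor whose $k$th factor is $1$, $\sigma_3$, $\sigma_1$ or $\sigma_2$, according as $J\cap\{2k-1,2k\}$ is $\emptyset$, $\{2k-1\}$, $\{2k\}$ or $\{2k-1,2k\}$. The $w_J$ are self-adjoint and span a dense subspace of $M$. They satisfy $\alpha_g(w_J)=\chi_J(g)w_J$, and $\tau(w_J)=0$ for $J\ne\emptyset$. Consider the separable unital algebra
\[
A=\{a\in C(E,M):a(gz)=\alpha_g(a(z))\text{ for all }g\in G,\ z\in E\}.
\]
Its centre contains $C(X)$, where $X=E/G$.

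We first compute $\Prim(A)$. For $z\in E$, the function $e_{J,z}(y)=\prod_{i\in J}\langle y_i,z_i\rangle$ has parity $J$ and equals $1$ at $z$. Hence $e_{J,z}w_J\in A$, and the evaluation $\ev_z:A\to M$ is onto. An irreducible representation of $A$ restricts on $C(X)$ to evaluation at some orbit $Gz$. Every $a\in\ker\ev_z$ is a norm limit of elements $fa$, with $f\in C(X)$ vanishing at $Gz$. So the representation factors through $\ev_z$. Since $M$ is simple, $Gz\mapsto\ker\ev_z$ is a bijection from $X$ onto $\Prim(A)$. It is a homeomorphism, because $C(X)\subseteq A$ and the functions $Gz\mapsto\|a(z)\|$ are continuous.

Suppose that $s:X\to P(A)$ is a continuous section of $\kappa$. Then $s(Gz)=\phi_z\circ\ev_z$ for a unique pure state $\phi_z$ of $M$, and $\phi_{gz}\circ\alpha_g=\phi_z$. The real function $f_J(y)=\phi_y(w_J)$ therefore has parity $J$. It is continuous, since near any point $z$ it equals $s(Gy)(e_{J,z}w_J)/e_{J,z}(y)$. By Lemma \ref{lem:bu}, there is $z\in E$ with $\phi_z(w_J)=0$ for all $J\ne\emptyset$. Then $\phi_z=\tau$, which is not pure. This is a contradiction.
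\end{proof}

\begin{remark}\label{rem:glimm}
The Global Glimm Problem, as stated in \cite{tv2}, asks whether every nowhere scattered algebra has the Global Glimm Property. In a unital algebra this property provides an element $r$ with $r^2=0$ that lies in no proper ideal. The algebra $A$ above is nowhere scattered, and it has no such element. Indeed, let $r^2=0$ and $a=r+r^*$. Lemma \ref{lem:bu}, applied to $f_J(z)=\tau(a(z)w_J)$, gives a point $z$ at which $a(z)$ is a scalar, because $\tau$ is faithful. Then $r(z)$ is normal and has square zero, so $r\in\ker\ev_z$. The problem thus has a negative answer. We record this as a by-product and make no claim of priority for it.
\end{remark}

\section{Homogeneity with parameters}

In this section we prove Theorem \ref{thm:kos}, so $A$ is simple and non-elementary. A finite dimensional compact metric space embeds in a cube $I^d$. By Theorem \ref{thm:main}, $P(A)$ is homeomorphic to $\R^\N$, so Tietze's theorem extends $\phi$ and $\psi$ to that cube. We therefore assume from now on that $X=I^d$.

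We adapt the argument of \cite{fkk,kos}. From \cite[Property 1.3 and Section 3]{kos} we need the following averaging result, which holds in every C*-algebra.

\begin{theorem}\label{thm:avg}
Let $\omega$ be a pure state of $\tilde A$, let $F\subseteq\tilde A$ be finite and let $\eps>0$. There are $y_1,\dots,y_n\in\tilde A$ such that $\sum_iy_iy_i^*\le1$, $\omega(\sum_iy_iy_i^*)=1$, and $\|[f,\sum_iy_iky_i^*]\|\le\eps\|k\|$ for all $f\in F$ and $k\in\tilde A$.
\end{theorem}

\subsection{Fields of vectors}

Put $B=C(X,\tilde A)$. A \emph{family} is a continuous map $\phi:X\to P(A)$. We regard $\phi_x$ as a pure state of $\tilde A$, with GNS triple $(\pi_x,H_x,\xi_x)$. For $b\in B$, let $\phi(b)$ be the continuous function $x\mapsto\phi_x(b(x))$. Inequalities between such functions are understood to hold at every point. We also write
\[
\hat b(x)=\pi_x(b(x))\xi_x,\qquad\|b\|_\phi=\max_x\|\hat b(x)\|.
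\]
If $u\in B$ is unitary, then $\phi^u=\phi(u^*\cdot u)$ is again a family, and $(\phi^u)^v=\phi^{vu}$. Two families $\phi,\psi$ are \emph{$(G,\delta)$-close} if $|\phi(g)-\psi(g)|<\delta$ for every $g$ in the finite set $G\subseteq B$.

\begin{lemma}\label{lem:vector}
Let $\phi,\psi$ be families, let $G\subseteq B$ be finite and let $\delta>0$. There is $b\in B$ with $\phi(b^*b)=1$ such that
\begin{equation}\label{eq:good}
|\phi(b^*gb)-\psi(g)|<\delta\quad\text{and}\quad|\phi(gb)|<\delta\qquad\text{for all }g\in G.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $1\in G=G^*$. It is enough to obtain \eqref{eq:good}, since we can then start from a smaller $\delta$ and divide $b$ by $\phi(b^*b)^{1/2}$. We use induction on $d$, as in \cite{dd}. For $d=0$ the claim follows from Lemma \ref{lem:glimm}, applied to the GNS representation of $\phi$, and from the cyclicity of the GNS vector.

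Let $X=I^{d-1}\times I$. Apply the induction hypothesis on each level $I^{d-1}\times\{t\}$, and extend the resulting element constantly in the last variable. By compactness, there are $0=t_0<\dots<t_m=1$ and $b_1,\dots,b_m\in B$ such that $b_i$ satisfies \eqref{eq:good} with $\delta/2$ on a neighbourhood of $I^{d-1}\times[t_{i-1},t_i]$.

For $0<i<m$, apply the induction hypothesis once more on the level $t_i$, now to the set $G\cup b_i^*G\cup b_{i+1}^*G$. We get $c_i\in B$ that, near this level, satisfies \eqref{eq:good} with $\delta/2$, as well as $|\phi(b_j^*gc_i)|<\delta/2$ for $g\in G$ and $j\in\{i,i+1\}$. Expanding the products shows that $(\cos\theta)b_j+(\sin\theta)c_i$ satisfies \eqref{eq:good} near this level for every $\theta$. So we can take $b=b_i$ between the levels $t_{i-1}$ and $t_i$, except in thin disjoint neighbourhoods of the interior levels. In the neighbourhood of $t_i$ we rotate $b_i$ to $c_i$, and then $c_i$ to $b_{i+1}$.
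\end{proof}

\begin{lemma}\label{lem:patch}
Let $\phi$ be a family, let $b_1,c_1,\dots,b_m,c_m\in B$, and let $s\le t$ and $\gamma>0$. Suppose that for each $x$ there is a self-adjoint operator $T$ on $H_x$ with $s\le T\le t$ and $\|T\hat b_i(x)-\hat c_i(x)\|<\gamma$ for all $i$. Then there is a self-adjoint $h\in B$ with $s\le h\le t$ and $\|hb_i-c_i\|_\phi<\gamma$ for all $i$.
\end{lemma}

\begin{proof}
By Kaplansky's density theorem, we may take $T=\pi_x(h_x)$ with $h_x\in\tilde A$ and $s\le h_x\le t$. The same element $h_x$ satisfies the inequalities at all points near $x$. The conditions are convex in $h_x$, so a partition of unity gives $h$.
\end{proof}

\begin{lemma}\label{lem:cayley}
Let $b,c\in B$ satisfy $\phi(b^*b)=\phi(c^*c)=1$ and $\|b-c\|_\phi\le r<2$. For every $\gamma>0$ there is a unitary $v\in B$ with $\|v-1\|\le r$ and $\|vb-c\|_\phi<\gamma$.
\end{lemma}

\begin{proof}
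Let $R=r/\sqrt{4-r^2}$. The vectors $p=\hat b(x)+\hat c(x)$ and $q=i(\hat b(x)-\hat c(x))$ have real inner product, and $\|q\|\le R\|p\|$. So a self-adjoint operator of norm at most $R$, namely a multiple of a reflection, maps $p$ to $q$. Lemma \ref{lem:patch} gives a self-adjoint $h\in B$ with $\|h\|\le R$ and
\[
\|(1+ih)b-(1-ih)c\|_\phi=\|h(b+c)-i(b-c)\|_\phi<\gamma .
\]
The unitary $v=(1-ih)^{-1}(1+ih)$ satisfies $\|vb-c\|_\phi<\gamma$ and $\|v-1\|\le2R/\sqrt{1+R^2}=r$.
\end{proof}

\subsection{Intertwining}

\begin{proposition}\label{prop:step}
Let $\phi$ be a family, let $F\subseteq B$ be a finite set of contractions, and let $\eps_0>0$. There are a finite set $G\subseteq B$ and $\delta>0$ with the following property. If $\psi$ is $(G,\delta)$-close to $\phi$, then for every finite $G'\subseteq B$ and every $\delta'>0$ there is a unitary $u\in B$ such that $\phi^u$ is $(G',\delta')$-close to $\psi$ and $\|[u,f]\|<\eps_0$ for all $f\in F$.
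\end{proposition}

\begin{proof}
Let $\eps=\min\{1,\eps_0\}/23$. For each $x$, apply Theorem \ref{thm:avg} to $\phi_x$ and $\{f(x):f\in F\}$. Choose a neighbourhood of $x$ on which each $f\in F$ is within $\eps/2$ of $f(x)$, and on which $\phi(\sum_iy_iy_i^*)>1-\eps^2$. Take a finite subcover, and multiply the corresponding elements by the square roots of a subordinate partition of unity. Listing all the products, we obtain $y_1,\dots,y_n\in B$ such that $y=\sum_iy_iy_i^*$ satisfies $y\le1$ and $\phi(y)>1-\eps^2$, and
\begin{equation}\label{eq:comm}
\Big\|\Big[f,\sum_iy_iky_i^*\Big]\Big\|\le2\eps\|k\|\qquad\text{for all }f\in F,\ k\in B .
\end{equation}
Put $G=\{y_jy_i^*:1\le i,j\le n\}$, and choose $\delta>0$ with $16n\delta<(\eps/n)^2$.

Given $\psi$, $G'$ and $\delta'$, take $b$ from Lemma \ref{lem:vector} for the set $G\cup G'$ and the constant $\min\{\delta,\delta'/2\}$. Let $p_i=y_i^*(1+b)$ and $q_i=y_i^*(1-b)$. With $g=y_jy_i^*$ we have
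\[
|\phi(q_j^*p_i)|=|\phi(g)-\phi(b^*gb)+\phi(gb)-\phi(b^*g)|<4\delta .
\]
For $x\in X$, consider the operators $L=\sum_i\langle\,\cdot\,,\hat p_i(x)\rangle\hat p_i(x)$ and $T=\delta(\delta+L)^{-1}$ on $H_x$. Then $0\le T\le1$ and $(1-T)^2\le L/\delta$. It follows that
\[
\|T\hat p_i(x)\|^2\le\|TLT\|\le\delta/4,\qquad\|(1-T)\hat q_j(x)\|^2\le16n\delta .
\]
By Lemma \ref{lem:patch}, there is $k\in B$ with $0\le k\le1$ such that $\|kp_i\|_\phi<\eps/n$ and $\|(1-k)q_i\|_\phi<\eps/n$ for all $i$.

Let $h=\sum_iy_iky_i^*$, so that $0\le h\le1$. Then $\|h(1+b)\|_\phi<\eps$ and $\|(y-h)(1-b)\|_\phi<\eps$. We also have $\|1-y\|_\phi^2\le\eps^2$ and $\|(1-y)b\|_\phi^2\le\eps^2+2n\delta\le2\eps^2$. Hence $\|(1-h)(1-b)\|_\phi<4\eps$. The unitary $w=e^{i\pi h}$ satisfies
\[
2(w-b)=(w-1)(1+b)+(w+1)(1-b).
\]
Since $|e^{i\pi t}-1|\le\pi t$ and $|e^{i\pi t}+1|\le\pi(1-t)$ for $t\in I$, we get $\|w-b\|_\phi\le5\pi\eps/2<8\eps$.

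By Lemma \ref{lem:cayley}, there is a unitary $v$ with $\|v-1\|\le8\eps$ for which $\|vw-b\|_\phi$ is as small as we wish. So we can arrange that $\phi^u$ is $(G',\delta')$-close to $\psi$, where $u=vw$. Finally, \eqref{eq:comm} gives $\|[w,f]\|\le2\pi\eps$ for $f\in F$, and therefore $\|[u,f]\|\le2\pi\eps+16\eps<\eps_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kos}]
For a unitary $U\in B$, let $F_n(U)=\{a_j,Ua_jU^*:j\le n\}$. For a family $\rho$, let $G$ and $\delta$ be given by Proposition \ref{prop:step} for $\rho^U$, $F_n(U)$ and $2^{-n}$. Enlarge $G$ to contain $a_1,\dots,a_n$, and decrease $\delta$ so that $\delta\le2^{-n}$. Denote by $\mathcal N_n(\rho,U)$ the set of families that are $(G,\delta)$-close to $\rho^U$.

Put $V_1=1$. If Lemma \ref{lem:vector} is applied with $1\in G$ and $\delta<1$, the element $b$ satisfies $\|1-b\|_\phi<2$. By Lemma \ref{lem:cayley}, it can then be approximated in $\|\cdot\|_\phi$ by unitaries. Hence there is a unitary $U_1$ with $\phi^{U_1}\in\mathcal N_1(\psi,V_1)$.

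Suppose that $\phi^{U_n}\in\mathcal N_n(\psi,V_n)$. Proposition \ref{prop:step}, applied to $\psi^{V_n}$, gives a unitary $v_n$ that commutes with $F_n(V_n)$ up to $2^{-n}$, and such that $V_{n+1}=v_nV_n$ satisfies $\psi^{V_{n+1}}\in\mathcal N_n(\phi,U_n)$. The same proposition, applied to $\phi^{U_n}$, now gives a unitary $u_n$ that commutes with $F_n(U_n)$ up to $2^{-n}$, and such that $U_{n+1}=u_nU_n$ satisfies $\phi^{U_{n+1}}\in\mathcal N_{n+1}(\psi,V_{n+1})$.

By the commutator estimates, the sequences $U_n^*aU_n$ and $U_naU_n^*$ converge uniformly on $X$ when $a=a_j$, and hence for every $a\in A$. Their limits define mutually inverse automorphisms $\beta_x$ and $\beta_x^{-1}$, both continuous in $x$ for the point-norm topology. In the same way, the $V_n$ define automorphisms $\gamma_x$. Letting $n\to\infty$ in $\phi^{U_n}\in\mathcal N_n(\psi,V_n)$ gives $\phi_x\circ\beta_x=\psi_x\circ\gamma_x$. The approximately inner automorphisms $\alpha_x=\beta_x\circ\gamma_x^{-1}$ have the required properties.
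\end{proof}

\end{document}
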